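# Genus-independent dimension and volume bounds for almost-Fuchsian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an almost-Fuchsian manifold of genus $g$ whose minimal surface has largest principal curvature $\lambda_0$. We prove that the limit set has Hausdorff dimension at most $1+\frac{13}{20}\lambda_0^2$, hence at most $1.65$ in every genus. For every $\lambda_0$ we construct examples of dimension greater than $1+\frac25\lambda_0^2$. We also prove that the convex core has volume at most $12\pi(g-1)\lambda_0$. All these results include the endpoint $\lambda_0=1$.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$. Let $M\cong S\times\mathbb R$ be a complete hyperbolic 3-manifold containing a closed minimal surface $\Sigma$ homotopic to $S\times\{0\}$. Write $\pm\lambda$, with $\lambda\ge0$, for the principal curvatures of $\Sigma$, and put $\lambda_0=\max\lambda$. Then $M$ is *almost-Fuchsian* if $\lambda_0<1$, and *weakly almost-Fuchsian* if $\lambda_0\le1$.

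Let $D$ be the Hausdorff dimension of the limit set, $C(M)$ the convex core, and $A=4\pi(g-1)$. We write $\langle\cdot\rangle$ for the average over $\Sigma$ with respect to the induced area.

### Known results

For $0<\lambda_0<1$, Huang and Wang [HW] proved
$$D<1+\lambda_0^2,\qquad \operatorname{Vol}C(M)\le A\Big(\frac{\lambda_0}{1-\lambda_0^2}+\frac12\log\frac{1+\lambda_0}{1-\lambda_0}\Big)=A\Big(2\lambda_0+\frac43\lambda_0^3+\cdots\Big).\tag{1}$$
A volume bound of the same kind appears in Krasnov–Schlenker [KS]. Both estimates in (1) become trivial as $\lambda_0\to1$. Later work gives the following.

* The dimension bound in (1) comes from Smirnov's bound $1+k^2$ for $k$-quasicircles [Sm], with $k=\lambda_0$. Ivrii [I] showed that the optimal quasicircle bound is $1+c_*k^2+o(k^2)$. Here $c_*<1$ by Hedenmalm [H], and $c_*\ge0.879$ by Astala–Ivrii–Perälä–Prause [AIPP]. This improves (1) for small $\lambda_0$, but cannot give a coefficient below $0.879$.
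* Sanders [S1] found discs of definite size in the domain of discontinuity, and recorded the question of whether $D$ can approach $2$.
* Huang and Lowe [HL] proved by compactness that $D\le2-\varepsilon(g)$ and $\operatorname{Vol}C(M)\le V(g)$ when $\lambda_0\le1$. Their constants are not explicit and depend on the genus.
* Sanders [S2] proved the lower bound $D\ge\langle\sqrt{1+\lambda^2}\rangle$, valid in every quasi-Fuchsian manifold. Its right side is at most $1+\frac12\langle\lambda^2\rangle$.

### New results

**Theorem A.** *Every weakly almost-Fuchsian manifold satisfies*
$$1+\tfrac{13}{20}\langle\lambda^2\rangle\ \le\ D\ \le\ 1+\tfrac{13}{20}\lambda_0^2 .$$
*In particular, $D\le1.65$ in every genus. Moreover, $D\le1+\frac{14}{27}\lambda_0^2+C\lambda_0^4$ for an absolute constant $C$.*

**Theorem B.** *Every weakly almost-Fuchsian manifold satisfies*
$$\operatorname{Vol}C(M)\le A\Big(\frac{16}{9}\lambda_0+\frac{10}{9}\lambda_0^3\Big)\le12\pi(g-1)\lambda_0 .$$

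**Theorem C.** *For every $\lambda_0\in(0,1]$ there is a weakly almost-Fuchsian manifold with largest principal curvature $\lambda_0$ and $D>1+\frac25\lambda_0^2$.*

Theorems A and B improve both estimates in (1) for every $\lambda_0>0$. They replace the constants of [HL] by $\varepsilon=0.35$ and $V=12\pi(g-1)$. Finite covers show that linear growth of the volume bound in $g$ is optimal. By Theorems A and C, the supremum of $D$ over all almost-Fuchsian manifolds lies in $[1.4,\,1.65]$. We do not determine its exact value.

We prove a gradient estimate for $\lambda$, and use it to bound the bottom of the spectrum of $M$ directly. The gradient estimate uses the classical $P$-function method of Payne and Modica. It is a quantitative counterpart of the Harnack-type estimate in [S1]. The spectral bound uses the vector-field form of Barta's inequality. In the examples, the zeros of the Hopf differential form a regular hyperbolic lattice, in the spirit of the Ahlfors–Grunsky example and of zero packing [H].

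## 2. Background and notation

Put
$$t=\lambda^2,\qquad L=\lambda_0^2,\qquad m=\langle t\rangle,\qquad c=\cosh r,\qquad s=\sinh r,\qquad T=\tanh^2r .$$
The Fuchsian case $L=0$ is trivial, so assume $0<L\le1$. The curvature of $\Sigma$ is $K=-1-t$, so Gauss–Bonnet gives $A=(1+m)|\Sigma|$. The second fundamental form is the real part of a holomorphic quadratic differential $q$, the Hopf differential, with $|q|^2=t$.

We use four known facts.

**(F1)** (Uhlenbeck [U].) The normal exponential map identifies $M$ with $\Sigma\times\mathbb R$ with the metric
$$dr^2+g_\Sigma\big((c+sB)\,\cdot\,,(c+sB)\,\cdot\,\big),$$
where $B$ is the shape operator. Conversely, this formula defines a complete hyperbolic metric for any solution of the Gauss–Codazzi equations on a closed surface with $\operatorname{tr}B=0$ and $\lambda\le1$.

**(F2)** (Uhlenbeck [U] for $\lambda_0<1$; Nguyen–Schlenker–Seppi [NSS] for $\lambda_0=1$.) The manifold $M$ is quasi-Fuchsian.

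**(F3)** (Sullivan [Su].) The bottom of the $L^2$-spectrum of a quasi-Fuchsian manifold is $\nu(M)=D(2-D)=1-(D-1)^2$, where $D\ge1$.

**(F4)** (Thurston [T].) If $M$ is quasi-Fuchsian and not Fuchsian, then $\partial C(M)$ has total area $2A$.

By (F1), the volume form of $M$ is $J\,dA_\Sigma\,dr$, where
$$J=c^2-ts^2=1+(1-t)s^2 .$$
We have $J_{rr}=2(2J-1-t)$ and $J_r^2=4(J-1)(J-t)$. Hence $n=J_r/(2J)$ satisfies
$$n_r+n^2=1-\frac t{J^2}.\tag{2}$$

## 3. A gradient estimate

Write $g_\Sigma=e^{2u}|dz|^2$ locally. Represent a section of the $j$-th power of the canonical bundle by its coefficient $\psi$ in the unit frame $(e^udz)^j$, and call $j$ its weight. The covariant derivatives
$$\nabla'\psi=e^{-u}(\psi_z-ju_z\psi),\qquad \nabla''\psi=e^{-u}(\psi_{\bar z}+ju_{\bar z}\psi)$$
have weights $j+1$ and $j-1$. They satisfy $(\nabla''\nabla'-\nabla'\nabla'')\psi=\frac j2K\psi$, and $\Delta=4\nabla''\nabla'$ on functions.

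Set $q_1=\nabla'q$, $q_2=\nabla'q_1$ and $p=|q_1|^2$. Since $\nabla''q=0$ and $\nabla'K=-\nabla't=-q_1\bar q$, we get
$$\nabla''q_1=Kq,\qquad \nabla''q_2=(\tfrac52K-t)q_1 .$$
It follows that
$$|\nabla t|^2=4tp,\qquad \tfrac14\Delta t=p-t(1+t),\tag{3}$$
$$\nabla'p=q_2\bar q_1+Kq_1\bar q,\qquad \tfrac14\Delta p=|q_2|^2+K^2t+(\tfrac72K-2t)p.\tag{4}$$
In particular, $p=|\nabla\lambda|^2$ wherever $\lambda\neq0$.

**Proposition 1.** *We have $p\le\frac{7+3L}{2}(L-t)\le5(L-t)$ on $\Sigma$.*

*Proof.* We may assume $p\not\equiv0$. For $\ell>L$ let $a=a_\ell=\max_\Sigma p/(\ell-t)$. At a point where this maximum is attained, $p=a(\ell-t)>0$ and $p+at$ is maximal.

At that point $\nabla'(p+at)=0$, so $q_2\bar q_1=-(a+K)q_1\bar q$. Therefore $|q_2|^2=(a+K)^2t$. By (3) and (4),
$$0\ge\tfrac12\Delta(p+at)=p(2a-7-11t)+2t(a-1-t)(a-2-2t)=a\,Q(a,\ell,t),$$
where
$$Q(a,\ell,t)=\ell(2a-7)-11\ell t+t+5t^2+\frac{4t(1+t)^2}{a}.$$
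This inequality bounds $a_\ell$ as $\ell\downarrow L$. So $a_\ell$ increases to a finite limit $a_*$. We have $p\le a_*(L-t)$ everywhere, and $Q(a_*,L,Ly)\le0$ for some $y\in[0,1]$.

Let $a_0=(7+3L)/2$. For $a\ge7/2$ we have $\partial_aQ(a,L,Ly)\ge2L-\frac{64}{49}L>0$. To prove $a_*\le a_0$, it therefore suffices to show $Q(a_0,L,Ly)>0$. Using $L\le1$, $a_0\le5$ and $1+Ly\ge\sqrt L(1+y)$, we find
$$\frac{5\,Q(a_0,L,Ly)}{L^2}\ge15-50y+25y^2+4y(1+y)^2=y(2y-1)^2+(37y^2-47y+15).$$
The last quadratic has discriminant $-11$, so it is positive. ∎

Integrating $\Delta(t^j)$ over $\Sigma$ and using (3) gives
$$\langle(1+t)t^j\rangle=j\langle p\,t^{j-1}\rangle\qquad(j\ge1).\tag{5}$$

**Corollary 2.** *We have $m\le\frac79L$ and $\big\langle(1+t)\log\frac1{1-t}\big\rangle\le(1+6L)m$.*

*Proof.* Equation (5) with $j=1$ and Proposition 1 give $m+m^2\le\frac{7+3L}2(L-m)$. At $m=\frac79L$ the left side is $\frac79L+\frac{49}{81}L^2$ and the right side is $\frac79L+\frac13L^2$. The first claim follows by monotonicity.

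For the second, expand $\log\frac1{1-t}=\sum_{j\ge1}t^j/j$. The term $j=1$ contributes at most $(1+L)m$. Since $p\le5(L-t)\le5L(1-t)$, equation (5) bounds the remaining terms by $5L\sum_{j\ge2}\langle(1-t)t^{j-1}\rangle\le5Lm$. ∎

## 4. The upper bounds in Theorem A

Let $X$ be a smooth vector field on $M$ and $f\in C_c^\infty(M)$. Expanding $\int|\nabla f+fX|^2\ge0$ and integrating by parts gives
$$\nu(M)\ge\inf_M\big(\operatorname{div}X-|X|^2\big).\tag{6}$$
A field normal to the equidistant surfaces leads, by (2), to the potential $t/J^2$. This potential does not decay in $r$ where $t=1$. We lower it there by adding a tangential component to $X$.

### 4.1. Reduction to one variable

Let $a>0$ be any constant with $p\le a(L-t)$. Define the constant $\rho$ and three functions of $r$ by
$$\rho=\frac{1+L}a,\qquad I=c^2-Ls^2\ \ (\ge1),\qquad \sigma=\frac1{1+\rho-LT},\qquad \Psi=\frac1a\max\Big\{\sigma^2,\ \sigma+\frac{\sigma^2}2\Big\}-T .$$
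Write $\Psi_+=\max(\Psi,0)$, and put
$$V=\frac{L\sigma}{Ic^2},\qquad W=V+\frac{L^2}{4I^2}\Psi_+ .$$

**Lemma 3.** *For every smooth function $\gamma(r)$,*
$$\nu(M)\ge\inf_{r}\,(1+\gamma'-\gamma^2-W).$$

*Proof.* Let $b=\sigma/(aI)$, a function of $r$, and take
$$X=(n+\gamma)\,\partial_r-\frac b{4J}\nabla t .$$
Here $\nabla t$ is the $g_\Sigma$-gradient, viewed as a vector field on $\Sigma\times\mathbb R$.

By (3), the tangential part of $X$ has divergence $-\frac bJ(p-t-t^2)$. By (F1), its squared length is at most
$$\frac{b^2\,tp\,(c+\lambda|s|)^2}{4J^2}\le\frac{b^2tp}{J^2}\Big(c^2-\frac J2\Big),$$
because $(c+\lambda|s|)^2\le2c^2+2ts^2=4c^2-2J$. Together with (2) and $p\le a(L-t)$, this gives $\operatorname{div}X-|X|^2\ge1+\gamma'-\gamma^2-U$, where
$$J^2U=t+bJ\big[a(L-t)-t-t^2\big]+ab^2t(L-t)\Big(c^2-\frac J2\Big).$$
By (6), it remains to show $U\le W$.

For fixed $r$ we have the identity
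$$t+abJ\big[L-(1+\rho)t\big]-VJ^2=-t(L-t)\frac{s^2}I .\tag{7}$$
Indeed, the left side is quadratic in $t$, and:

* at $t=0$ it equals $\sigma Lc^2/I-Vc^4=0$;
* at $t=L$ it equals $L-L\sigma\rho-L\sigma(1-LT)=0$;
* its $t^2$-coefficient is $\sigma s^2(1+\rho-LT)/I=s^2/I$.

Since $a(L-t)-t-t^2=a[L-(1+\rho)t]+t(L-t)$, identity (7) yields
$$U=V+\frac{t(L-t)}{J^2}\Big[bJ+ab^2\Big(c^2-\frac J2\Big)-\frac{s^2}I\Big].$$
The bracket is affine in $J$, and $0\le J\le c^2$. Evaluating at $J=0$ and $J=c^2$ and using $I\ge1$ shows that it is at most $c^2\Psi/I$.

Finally, $LJ=(L-t)c^2+tI$. The arithmetic–geometric mean inequality then gives $t(L-t)/J^2\le L^2/(4c^2I)$. Hence $U\le W$. ∎

### 4.2. Comparison with a solvable potential

Take $a=5$, so that $\sigma=5/(6+L-5LT)$. Put
$$\beta=\sqrt{2-\tfrac53L},\qquad v=\tfrac9{25}L+\tfrac35\beta .$$

**Lemma 4.** *We have $W\le\dfrac{L^2}{16}+\dfrac{Lv}{\cosh^2\beta r}$.*

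*Proof.* Regard $\sigma$ and $\Psi$ as functions of $T\in[0,1]$. Both are convex.

*Step 1: bounding $V$.* The function $v$ is concave in $L$, with
$$v(0)=\tfrac35\sqrt2>\tfrac{61}{72},\qquad v(1)=\tfrac9{25}+\tfrac{\sqrt3}5>\tfrac57-\tfrac1{72}.$$
Therefore
$$v\ge\tfrac56-\tfrac5{42}L-\tfrac{2L-1}{72}\ge\tfrac56-\tfrac5{42}L-\tfrac{L^2}{72}.$$
The function $\sigma\cdot(1-\frac23LT)=\frac23+\frac{3-2L}{15}\sigma$ is convex in $T$. At $T=0$ it equals $\frac5{6+L}\le\frac56-\frac5{42}L$, and at $T=1$ it equals $\frac56$. Hence
$$\sigma\cdot(1-\tfrac23LT)\le\tfrac56-\tfrac5{42}L(1-T)\le v+\tfrac L4\big(\tfrac L{18}+\tfrac T2\big).$$
Multiply by $L/\big(Ic^2(1-\frac23LT)\big)$, and use $c^{-2}=1-T$, $I\ge1$ and $L\le1$. This gives
$$V\le\frac{Lv}{I\,(c^2-\frac23Ls^2)}+\frac{L^2}4\,\Xi,\qquad \Xi=\Big(\frac L{18}+\frac T2\Big)\frac{3(1-T)}{3-2T}.\tag{8}$$

*Step 2: $\Psi_++\Xi\le\frac14$.* First, $\Xi\le\frac14$. It suffices to check this for $L=1$, where it reads $18T^2-22T+7\ge0$. This quadratic has negative discriminant.

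It remains to show $\Psi+\Xi\le\frac14$. We use three values of $\Psi$.

* The quantity $\Psi(0)+\frac L{18}=\frac1{6+L}+\frac5{2(6+L)^2}+\frac L{18}$ is convex in $L$. It equals $\frac{17}{72}$ at $L=0$ and $\frac{110}{441}$ at $L=1$, so it is less than $\frac14$.
* Since $\sigma(\frac34)\le\frac{20}{13}$, we have $\Psi(\frac34)\le\frac{92}{169}-\frac34<-\frac15$.
* Since $\sigma(1)\le\frac52$, we have $\Psi(1)\le\frac14$.

On $[0,\frac34]$ we have $\Psi+\Xi\le\Psi+\frac L{18}+\frac T2$. On $[\frac34,1]$ we have $\Psi+\Xi\le\Psi+\frac53(1-T)$. Each majorant is convex, and is at most $\frac14$ at both ends of its interval. This proves Step 2.

*Step 3: the denominator in (8).* For $\theta\in[0,1]$ we have $|\sinh\theta r|\le\theta|\sinh r|$, so $1+\theta^2s^2\ge\cosh^2\theta r$. The Euler product for $\cosh$ gives $\cosh x\cosh y\ge\cosh\sqrt{x^2+y^2}$. Thus
$$I\,(c^2-\tfrac23Ls^2)=\big(1+(1-L)s^2\big)\big(1+(1-\tfrac23L)s^2\big)\ge\cosh^2\beta r .$$
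Since $W\le V+\frac{L^2}4\Psi_+$, the three steps prove the lemma. ∎

### 4.3. Conclusion

Take $\gamma=k\tanh\beta r$ with $k=\frac35L$. Since $k(k+\beta)=Lv$,
$$\gamma'-\gamma^2=-k^2+\frac{Lv}{\cosh^2\beta r}.$$
Lemmas 3 and 4 give
$$\nu(M)\ge1-\tfrac9{25}L^2-\tfrac1{16}L^2=1-\big(\tfrac{13}{20}L\big)^2 .$$
By (F3), $D\le1+\frac{13}{20}L$.

For the last assertion of Theorem A we may assume $L\le\frac12$. Apply Lemma 3 with $a=(7+3L)/2$. Uniformly in $r$, and with absolute constants, $\sigma=\frac79+O(L)$ and $\Psi=O(1)$. Also $I=c^2(1-LT)$. So $W\le w\,c^{-4}$ for a constant $w=\frac79L+O(L^2)$.

Take $\gamma=w(\tanh r-\frac13\tanh^3r)$. Then $\gamma'=wc^{-4}$ and $|\gamma|\le\frac23w$. Hence $D-1\le\frac23w=\frac{14}{27}L+O(L^2)$. ∎

## 5. The lower bound in Theorem A

Let $\bar J=\langle J\rangle=c^2-ms^2$, $k=\frac{13}{20}m>0$ and $\varphi=c^{-k}$. The function $f=\bar J^{-1/2}\varphi$ depends only on $r$ and lies in $H^1(M)$. Integration by parts and (2), with $m$ in place of $t$, give
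$$\frac1{|\Sigma|}\int_M\big(|\nabla f|^2-(1-k^2)f^2\big)=\int_{\mathbb R}\Big(\varphi'^2+k^2\varphi^2-\frac{m\varphi^2}{\bar J^2}\Big)dr.\tag{9}$$

Put $E_j=\int_{\mathbb R}c^{-2k-2j}dr$, so that $E_{j+1}=\frac{2k+2j}{2k+2j+1}E_j$. Since $-\varphi''+k^2\varphi=k(k+1)c^{-2}\varphi$, the first two terms on the right of (9) integrate to $k(k+1)E_1$.

The mean of $T$ for the probability measure $c^{-2k-4}dr/E_2$ is $1-E_3/E_2=1/(2k+5)$. By Jensen's inequality,
$$\int_{\mathbb R}\frac{\varphi^2}{\bar J^2}\,dr=\int_{\mathbb R}\frac{c^{-2k-4}}{(1-mT)^2}\,dr\ge\frac{2k+2}{2k+3}\Big(\frac{2k+5}{2k+5-m}\Big)^2E_1 .$$
So (9) is negative provided $k(2k+3)(2k+5-m)^2<2m(2k+5)^2$. After division by $m$, the right side minus the left side is exactly
$$1.25-0.975\,m+0.6695\,m^2-0.07605\,m^3,$$
which is positive on $[0,1]$. Thus $\nu(M)<1-k^2$, and $D>1+k$ by (F3). This completes the proof of Theorem A. ∎

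## 6. Proof of Theorem B

Since $M$ is not Fuchsian, the maximum principle puts $\Sigma$ in the interior of $C(M)$. By convexity and compactness, the normal geodesic through $x\in\Sigma$ meets $C(M)$ in a segment $-h_-(x)\le r\le h_+(x)$. Regard $h_\pm$ as one function $h$ on two copies of $\Sigma$. In this section $\langle\cdot\rangle$ averages over both copies. Integrating $J$ in $r$ gives
$$\frac{\operatorname{Vol}C(M)}A=\frac{\langle(1+t)h\rangle+\langle(1-t)\sinh h\cosh h\rangle}{1+m}.\tag{10}$$

Put $\xi=(1-t)\sinh^2h$ and $\eta=(1-t)\cosh^2h=\xi+1-t$. The projection $\Sigma\times\mathbb R\to\Sigma$ has Jacobian at most $1/J$ on every tangent 2-plane of $M$. Apply the area formula on the Lipschitz surface $\partial C(M)$, where $J=1+\xi$. With (F4), this gives $2|\Sigma|\langle1+\xi\rangle\le2A$. Therefore
$$\langle\xi\rangle\le m,\qquad\langle\eta\rangle\le1 .$$

Let $\mu=\sqrt m$. By Cauchy–Schwarz, the second average in (10) is $\langle\sqrt{\xi\eta}\rangle\le\mu$.

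For the first average, note that $t<1$ almost everywhere by Corollary 2. At such points
$$h=\log(\sqrt\xi+\sqrt\eta)+\tfrac12\log\tfrac1{1-t}.$$
Also $\langle(1+t)^2\rangle\le(1+m)^2+m(L-m)$. Jensen's inequality for the probability density $(1+t)/(1+m)$, followed by Cauchy–Schwarz, gives
$$\frac{\langle(1+t)\log(\sqrt\xi+\sqrt\eta)\rangle}{1+m}\le\log\frac{(1+\mu)\langle(1+t)^2\rangle^{1/2}}{1+m}\le\log(1+\mu)+\frac{m(L-m)}{2(1+m)}.$$

Insert these estimates and Corollary 2 into (10):
$$\begin{aligned}\frac{\operatorname{Vol}C(M)}A&\le\log(1+\mu)+\frac{2\mu+m(1+7L-m)}{2(1+m)}\\&=\log(1+\mu)+\mu+\frac{\mu^2}2+\frac{\frac72L\mu^2-\mu^3(1+\mu)}{1+\mu^2}\\&\le2\mu+\tfrac74L\mu-\tfrac23\mu^3 .\end{aligned}$$
The last line uses $\log(1+\mu)\le\mu-\frac{\mu^2}2+\frac{\mu^3}3$ and $2\mu\le1+\mu^2\le1+\mu$.

The final expression increases with $\mu\in[0,1]$, and $\mu\le\frac89\lambda_0$ by Corollary 2. So it is at most
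$$\tfrac{16}9\lambda_0+\tfrac{2378}{2187}\lambda_0^3\le\tfrac{16}9\lambda_0+\tfrac{10}9\lambda_0^3\le3\lambda_0 .\qquad∎$$

## 7. Proof of Theorem C

Since $\frac{13}{20}\cdot0.62>\frac25$, Theorem A reduces the problem to constructing an example with $m\ge0.62\,\lambda_0^2$.

### 7.1. Construction

Glue unit Euclidean equilateral triangles, nine around each vertex, into a simply connected surface. Conformally this is the hyperbolic plane $(\mathbb H^2,g_0)$, and its symmetry group $\mathcal G$ is the $(2,3,9)$ reflection group.

The cone angles are $3\pi$. So $dz^2$, in a Euclidean coordinate on one triangle, extends to a holomorphic quadratic differential $q_0$ with simple zeros at the vertices. Orientation-preserving elements of $\mathcal G$ multiply $q_0$ by cube roots of unity. Hence $q_0$ descends to the closed surface defined by some torsion-free, orientation-preserving subgroup of finite index.

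For the metric $e^{2u}g_0$ and the Hopf differential $\epsilon q_0$, the Gauss equation is
$$\Delta_{g_0}u+1=e^{2u}(1+\lambda^2),\qquad\lambda=\epsilon e^{-2u}|q_0|_{g_0}.$$
As in [U], we continue the solution $(\epsilon,u)=(0,0)$ to $\epsilon>0$, here among $\mathcal G$-invariant functions. As long as $\lambda\le1$, the linearization $\Delta_{g_0}-2e^{2u}(1-\lambda^2)$ is invertible, and the maximum principle gives $\frac12\le e^{2u}\le1$. The implicit function theorem and elliptic estimates therefore continue the solution as long as $\lambda\le1$. Since $\lambda\ge\epsilon|q_0|_{g_0}$, the value $\max\lambda$ reaches any prescribed $\lambda_0\in(0,1]$. Then (F1) produces $M$.

Let $\phi=-\log\lambda\ge0$. A fundamental domain for $\mathcal G$ is the Euclidean right triangle $\mathcal T$ with vertices $0$, $\frac12$ and $o=\frac12+\frac i{2\sqrt3}$. By reflection, $\phi|_{\mathcal T}$ extends to a smooth function on $\mathbb C\setminus\Omega$, where $\Omega=\mathbb Z+e^{i\pi/3}\mathbb Z$. This extension is invariant under all symmetries of $\Omega$.

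From now on, derivatives are Euclidean, and subscripts $1,2$ denote the two partial derivatives. We have
$$g_\Sigma=\epsilon e^\phi|dz|^2,\qquad\Delta\phi=4\epsilon\cosh\phi,\qquad m=\frac{\int_{\mathcal H}e^{-\phi}}{\int_{\mathcal H}e^{\phi}},\tag{11}$$
where $\mathcal H$ is the Voronoi hexagon of $\Omega$ about $0$.

Near $0$, the function $\phi+\frac23\log|z|$ is smooth in the conformal coordinate $\zeta=z^{2/3}$, and is invariant under rotation of $\zeta$ by $2\pi/9$. Its $\zeta$-gradient thus vanishes at $0$, so
$$\nabla\big(\phi+\tfrac23\log|z|\big)=O(|z|^{1/3}).\tag{12}$$

### 7.2. Comparison with a Green's function

**Lemma 5.** *Let $w$ be smooth on $\mathbb C\setminus\Omega$ and invariant under the symmetries of $\Omega$. Write $w_j^+=\max(w_j,0)$. Suppose that, for $j=1,2$, we have $w_j^+\Delta w_j\ge0$ on $\mathcal T\setminus\{0\}$ and $w_j^+\to0$ as $z\to0$ in $\mathcal T$. Then $w_1,w_2\le0$ on $\mathcal T\setminus\{0\}$, and $w\ge w(o)$ everywhere.*

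*Proof.* The function $\Theta=(w_1^+)^2+(w_2^+)^2$ is $C^1$ and weakly subharmonic on $\mathcal T\setminus\{0\}$. We check that its normal derivative vanishes on the sides.

On each leg, the normal derivative of $w$ and the mixed derivative $w_{12}$ vanish by symmetry, which suffices. On the hypotenuse, $\nabla w$ is tangential, so $w_1$ and $w_2$ have the same sign. There the normal derivative of $\Theta$ is either zero or that of $|\nabla w|^2$, which vanishes by symmetry.

So $\Theta$ extends by reflection to a bounded subharmonic function on $\mathbb C\setminus\Omega$ that tends to $0$ at $\Omega$. The singularities are removable, and Liouville's theorem gives $\Theta\equiv0$. Finally, both coordinates are nondecreasing along the segment from any point of $\mathcal T$ to $o$, so $w\ge w(o)$. ∎

We have $\Delta\phi_j=4\epsilon(\sinh\phi)\phi_j$. By (12), Lemma 5 applies to $\phi$. Hence $e^{-\phi(o)}=\lambda_0$, and $\Delta\phi_j\le0$ on $\mathcal T\setminus\{0\}$.

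Let $\sigma_\Omega$ be the Weierstrass sigma function of $\Omega$. Put
$$x=\frac{2\pi}{\sqrt3}|z|^2,\qquad F(x)=\frac{x-1-\log x}3,\qquad P(z)=\log\Big|\frac{\sigma_\Omega(z)}z\Big|=\frac16\sum_{\omega\in\Omega\setminus0}\log\Big|1-\frac{z^6}{\omega^6}\Big| .$$
For the hexagonal lattice, $|\sigma_\Omega|e^{-x/2}$ is invariant under all symmetries of $\Omega$. Hence so is
$$G=F(x)-\tfrac23P=-\tfrac23\log\big(|\sigma_\Omega|e^{-x/2}\big)+\text{const}.$$
Moreover, $\Delta G$ is constant off $\Omega$. Thus $w=G-\phi$ has $\Delta w_j=-\Delta\phi_j\ge0$ on $\mathcal T\setminus\{0\}$, and $\nabla w\to0$ at $0$ by (12). Lemma 5 gives
$$\phi-\phi(o)\le G-G(o).\tag{13}$$

### 7.3. Estimating $m$

The $j$-th hexagonal shell of $\Omega$ has $6j$ points, of modulus at least $\frac{\sqrt3}2j$. The first shell has modulus $1$. So
$$\tfrac16\sum_{\omega\neq0}|\omega|^{-6}\le1+\tfrac{64}{27}\sum_{j\ge2}j^{-5}<1.09 .$$
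On $\mathcal H$ we have $|z|^6\le\frac1{27}$, and therefore $-\frac{1.09}{26}\le P\le\frac{1.09}{27}$. Hence $\frac23(P(o)-P)<0.055$ on $\mathcal H$.

The function $F$ is nonnegative, decreases to $F(1)=0$, and then increases. The maximum of $x$ on $\mathcal H$ is attained at $o$. So (13) gives
$$\phi-\phi(o)\le F(\min\{x,1\})+0.055\quad\text{on }\mathcal H .$$
The right side is radially nonincreasing, and $\mathcal H$ has the same area as the disc $\{x\le1\}$. Comparing integrals over $\mathcal H$ with integrals over this disc, we obtain from (11)
$$m\ge\lambda_0^2\,e^{-0.11}\,\frac{\int_0^1e^{-F}dx}{\int_0^1e^{F}dx}.$$
Taylor's formula gives
$$\int_0^1e^{-F}dx\ge\int_0^1x^{1/3}\Big(1+\frac{1-x}3\Big)dx=\frac67,$$
$$\int_0^1e^{F}dx\le\int_0^1x^{-1/3}\Big(1-\frac{1-x}3+\frac{(1-x)^2}{18}\Big)dx=\frac{99}{80}.$$
Since $e^{-0.11}>0.8958$, we conclude that $m>0.8958\cdot\frac{160}{231}\,\lambda_0^2>0.62\,\lambda_0^2$. This proves Theorem C. ∎

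## References

[AIPP] K. Astala, O. Ivrii, A. Perälä, I. Prause, *Asymptotic variance of the Beurling transform*, Geom. Funct. Anal. 25 (2015), 1647–1687.

[H] H. Hedenmalm, *Bloch functions, asymptotic variance, and geometric zero packing*, Amer. J. Math. 142 (2020).

[HL] Z. Huang, B. Lowe, *Beyond almost Fuchsian space*, arXiv:2104.11284.

[HW] Z. Huang, B. Wang, *On almost-Fuchsian manifolds*, Trans. Amer. Math. Soc. 365 (2013), 4679–4698.

[I] O. Ivrii, *Quasicircles of dimension $1+k^2$ do not exist*, arXiv:1511.07240.

[KS] K. Krasnov, J.-M. Schlenker, *Minimal surfaces and particles in 3-manifolds*, Geom. Dedicata 126 (2007).

[NSS] M.-T. Nguyen, J.-M. Schlenker, A. Seppi, *Weakly almost-Fuchsian manifolds are nearly-Fuchsian*, arXiv:2501.12277.

[S1] A. Sanders, *Domains of discontinuity for almost-Fuchsian groups*, arXiv:1310.6412.

[S2] A. Sanders, *Entropy, minimal surfaces and negatively curved manifolds*, arXiv:1404.1105.

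[Sm] S. Smirnov, *Dimension of quasicircles*, Acta Math. 205 (2010).

[Su] D. Sullivan, *Related aspects of positivity in Riemannian geometry*, J. Differential Geom. 25 (1987).

[T] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes, Chapter 8.

[U] K. Uhlenbeck, *Closed minimal surfaces in hyperbolic 3-manifolds*, in Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103 (1983).
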